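# COMPLETE KÄHLER METRICS OF STRONGLY NEGATIVE CURVATURE ON BOUNDED SYMMETRIC DOMAINS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every bounded symmetric domain carries a complete Kähler metric whose holomorphic bisectional curvature is at most $-1$. In rank at least two, Yang showed that the curvature of such a metric is unbounded. We find the exact rate: a lower bound $-C\kappa(r)^2$ at distance $r$ is possible if and only if $\int^\infty dr/\kappa(r)<\infty$. Complete Kähler metrics of bisectional curvature at most $-1$ also exist on bounded homogeneous domains and on Teichmüller spaces. The same integral decides how slowly the curvature of a complete bounded complex submanifold of Euclidean space can grow.

## 1. Introduction and the main results

We write $\Delta$ for the unit disc in $\mathbb C$ and $\mathrm{Bisec}$ for the holomorphic bisectional curvature of a Kähler metric. A path is *divergent* if it leaves every compact set, and a metric is *complete* if all divergent paths have infinite length.

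Yang asked whether $\mathbb C^N$ has complete bounded complex submanifolds. His reason was that they would yield complete metrics with curvature bounded above by a negative constant; see [Y2], [A]. Jones [J] found the first examples. Globevnik [G1], [G2] found complete closed hypersurfaces in the ball and in every pseudoconvex domain.

Behind this problem lies the question of which complex manifolds admit strongly negative curvature. Here bounded symmetric domains of rank at least two are the basic test. Yang [Y1] proved that they have no complete Kähler metric with $-C\le \mathrm{Bisec}\le -1$. Seshadri and Zheng [SZ] extended this to all products. Tam and Yu [TY] weakened the lower bound, for products, to $\mathrm{Ric}\ge -C(1+r)^2$, where $r$ is the distance from a fixed point.

For products, the question whether the lower bound can be dropped altogether is known as Mok's problem. Broder and Gaussier [BG] recently showed that it cannot. They observed that a manifold with a complete bounded immersion into $\mathbb C^N$ has a complete Kähler metric with $\mathrm{Bisec}\le-1$, and that the class of such manifolds is closed under products. By [J] this covers the polydiscs. We know of no earlier example on an irreducible domain of rank at least two.

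Our main result covers all ranks and all types, including the exceptional ones.

**THEOREM 1.1** *Every bounded symmetric domain carries a complete Kähler metric with a bounded potential and with $\mathrm{Bisec}\le -1$.*

We also determine precisely when Yang's obstruction applies. Throughout, $\kappa\colon[0,\infty)\to[1,\infty)$ is continuous and nondecreasing. The relevant condition is
$$\int_0^\infty\frac{dr}{\kappa(r)}<\infty. \tag{1.1}$$

**THEOREM 1.2** *Let $\Omega$ be a bounded symmetric domain of rank at least two. The following are equivalent:*

*(i) $\Omega$ has a complete Kähler metric with $-C\kappa(r)^2\le \mathrm{Bisec}\le-1$ for some $C$;*

*(ii) $\Omega$ has a complete Kähler metric with $\mathrm{Bisec}\le-1$ and $\mathrm{Ric}\ge -C\kappa(r)^2$ for some $C$;*

*(iii) $\kappa$ satisfies (1.1).*

For example, curvature growth $r^2(\log r)^{2+\varepsilon}$ is possible for each $\varepsilon>0$, while growth $r^2(\log r)^2$ is not. In particular the exponent $2$ in [TY] is sharp.

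Theorem 1.1 passes to many other manifolds.

**COROLLARY 1.1** *Suppose that a complex manifold $X$ has a holomorphic immersion into a bounded symmetric domain such that the pullback of the Bergman metric is complete. Then $X$ has a complete Kähler metric with $\mathrm{Bisec}\le-1$.*

The hypothesis is preserved by products, coverings and passage to closed submanifolds. It holds for complete bounded submanifolds of $\mathbb C^N$, as one sees by placing them in a large ball.

**COROLLARY 1.2** *Every bounded homogeneous domain, every Teichmüller space $T_g$ with $g\ge2$, and every finite product of such manifolds has a complete Kähler metric with $\mathrm{Bisec}\le-1$.*

Finally, (1.1) is also the threshold in Yang's problem itself.

**THEOREM 1.3** *A complete bounded immersed complex submanifold of a Euclidean space satisfying $\mathrm{Ric}\ge-C\kappa(r)^2$, for some $C$, exists if and only if (1.1) holds. It can be taken to be an embedded disc in $\mathbb C^N$, where $N$ is an absolute constant.*

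The proof of Theorem 1.1 constructs no map to $\mathbb C^N$. A complete bounded submanifold carries a complete metric with $\mathrm{Bisec}\le0$ and a bounded potential, and we show that these intrinsic properties suffice. We obtain them by averaging the dilates of the Bergman metric. Lengths add like $\int s$ while potentials add like $\int s^2$, a balance familiar from [J] and [N].

We do not know whether Theorem 1.1 holds for all bounded convex domains. Nor do we settle Globevnik's question whether the ball of $\mathbb C^n$ has a complete proper embedding into the ball of $\mathbb C^{n+1}$.

## 2. The main lemma. Reduction to nonpositive curvature

Subscripts denote derivatives in constant directions; for example, $\Phi_{v\bar v}=\sum\Phi_{j\bar k}v_j\bar v_k$. A smooth strictly plurisubharmonic function $\Phi$ defines the Kähler metric $|v|_\Phi^2=\Phi_{v\bar v}$. Put
$$Q_\Phi(v,w,u)=\Phi_{v\bar vw\bar w}-2\Re\,\Phi_{vw\bar u}+\Phi_{u\bar u}.$$
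The usual formula for the curvature tensor can then be written as
$$-R_\Phi(v,w)=\min_u Q_\Phi(v,w,u),\qquad \mathrm{Bisec}(v,w)=\frac{R_\Phi(v,w)}{|v|_\Phi^2|w|_\Phi^2}. \tag{2.1}$$
Two classical facts follow at once. Since $Q_\Phi$ is linear in $\Phi$, the condition $R_\Phi\le0$ is preserved by positive sums and integrals of potentials. Also, bisectional curvature does not increase on passing to a complex submanifold.

We use the following facts about a bounded symmetric domain $\Omega\subset\mathbb C^n$ in its Harish-Chandra realization; see [M].

- $\Omega$ is the open unit ball of a complex norm $p$.
- Its Bergman metric has nonpositive bisectional curvature.
- If the rank is at least two, there are vectors $e_1,e_2$ with $p(ae_1+be_2)=\max(|a|,|b|)$.

For $z\in\Omega$ define
$$t(z)=\log\frac1{1-p(z)},\qquad \|v\|_z=\inf\{1/a\colon\ a>0,\ z+a\Delta v\subset\Omega\}.$$
By convexity, $\|\cdot\|_z$ is a norm. If $\|v\|_z<1$ then $p(z\pm v)<1$. So, by convexity again, the one-sided derivatives of $p$ at $z$ in the directions $\pm v$ are at most $1-p(z)$. Hence along every $C^1$ path $\gamma$
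$$|(t\circ\gamma)'|\le\|\gamma'\|_\gamma\quad\text{almost everywhere}. \tag{2.2}$$

The construction is contained in the following lemma.

**LEMMA 2.1** *Let $s\colon[0,\infty)\to(0,1]$ be continuous and nonincreasing, and assume that $A=2n\bigl(1+\int_0^\infty s^2\bigr)$ is finite. There is a smooth function $\varphi$ on $\Omega$ such that*

*(i) $0\le\varphi\le A$;*

*(ii) $\varphi_{v\bar v}(z)\ge s(t(z))^2\|v\|_z^2/64$;*

*(iii) $R_\varphi\le0$;*

*(iv) if $\varphi$ is differentiated in $j$ of the two directions $v,\bar v$ and in $k$ of the two directions $w,\bar w$, with $j+k\ge1$, the result at $z$ has modulus at most $C_n\,\varphi_{v\bar v}^{\,j/2}\,\|w\|_z^k$.*

We prove it in Sections 3 and 4. The next lemma makes the curvature strongly negative. When $\varphi=|F|^2$ with $F$ holomorphic, it amounts to pulling back the metric of a ball, which is the step used in [BG]. Computations of this kind go back to Klembeck [K].

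**LEMMA 2.2** *Let $\varphi$ be smooth and strictly plurisubharmonic, with $R_\varphi\le0$ and $\varphi<B$. Then $\Phi=-\log(B-\varphi)$ defines a Kähler metric with $\mathrm{Bisec}\le-1$.*

**Proof.** Fix a point and choose coordinates centered there. Adding a constant to $\varphi$ and $B$ and rescaling both, we may assume $\varphi(0)=0$ and $B=1$.

Call a function *negligible* if its Taylor series at $0$ has no term of bidegree $(j,k)$ with $j\le2$ and $k\le2$. Negligible functions form an ideal, and they do not affect $Q$ at $0$. After a linear and a quadratic change of coordinates,
$$\varphi=2\Re\,a+|z|^2+P+E.$$
Here $a$ is a holomorphic polynomial with $a(0)=0$, $P$ has bidegree $(2,2)$, and $E$ is negligible. By (2.1), $P_{v\bar vw\bar w}=-R_\varphi(v,w)\ge0$.

Put $G=(a,z)/(1-a)$. This is a holomorphic map to $\mathbb C^{n+1}$ with $G(0)=0$, and
$$1-\varphi=|1-a|^2\Bigl(1-|G|^2-\frac{P+E}{|1-a|^2}\Bigr).$$
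So, up to a pluriharmonic function and a negligible one,
$$\Phi=|G|^2+\tfrac12|G|^4+P.$$
At $0$ this gives $|v|_\Phi=|G_v|$ and
$$Q_\Phi(v,w,u)=|G_{vw}-G_u|^2+|G_v|^2|G_w|^2+|\langle G_v,G_w\rangle|^2+P_{v\bar vw\bar w}\ \ge\ |v|_\Phi^2|w|_\Phi^2 .$$
The lemma follows from (2.1). ∎

**Proof of Theorem 1.1 and of (iii) ⇒ (i) in Theorem 1.2, assuming Lemma 2.1.** The rank of $\Omega$ is arbitrary here. Let $I=\int_0^\infty dr/\kappa<\infty$, and let $c>0$ be small. Define $\ell(t)$ and $s(t)$ by
$$t=\int_0^{\ell(t)}\kappa(cx)\,dx,\qquad s(t)=\ell'(t)=\frac1{\kappa(c\,\ell(t))}. \tag{2.3}$$
Then $s$ is continuous and nonincreasing, and $0<s\le1$. Moreover
$$\ell(t)\to\infty\quad(t\to\infty),\qquad \int_0^\infty s^2\,dt=\int_0^\infty\frac{d\ell}{\kappa(c\ell)}=\frac Ic .$$
Thus $A=2n(1+I/c)$. Fix $c$ so small that $64(A+1)c^2\le1$.

Take $\varphi$ from Lemma 2.1 and put
$$\Phi=-\log(A+1-\varphi).$$
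This function is bounded, and Lemma 2.2 gives $\mathrm{Bisec}\le-1$. By (i) and (ii) of Lemma 2.1,
$$|v|_\Phi^2\ge\frac{\varphi_{v\bar v}}{A+1}\ge c^2s(t(z))^2\|v\|_z^2. \tag{2.4}$$
By (2.2) and (2.4), the distance from $0$ satisfies
$$r(z)\ge c\,\ell(t(z)). \tag{2.5}$$
The sets $\{t\le \mathrm{const}\}$ are compact, so the metric is complete. Taking $\kappa(r)=(1+r)^2$ proves Theorem 1.1.

For the lower bound, expand $\Phi_{v\bar vw\bar w}$ by the chain rule. There is one term for each partition of $\{v,\bar v,w,\bar w\}$. It is the corresponding product of derivatives of $\varphi$, with a coefficient of modulus at most $6$, because $A+1-\varphi\ge1$. Taking $u=0$ in (2.1), and using (iv) and then (2.4), we get
$$-R_\Phi(v,w)\le\Phi_{v\bar vw\bar w}\le C\varphi_{v\bar v}\|w\|_z^2\le \frac{C'}{s(t(z))^2}\,|v|_\Phi^2|w|_\Phi^2 .$$
By (2.3) and (2.5), $1/s(t(z))\le\kappa(r(z))$. Hence $\mathrm{Bisec}\ge-C'\kappa(r)^2$. ∎

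It remains to prove Lemma 2.1.

## 3. Proof of Lemma 2.1, Part 1

Let $K$ be the Bergman kernel of $\Omega$ and put
$$\psi(z)=\log\frac{K(z,z)}{K(0,0)}.$$
Then $\psi$ is a potential of the Bergman metric, so $R_\psi\le0$. The estimates of this section use only that $\Omega$ is the unit ball of a norm. Such estimates are standard for convex domains (compare [Fr]), and we include the proofs.

**LEMMA 3.1** *For $z\in\Omega$ the following hold.*

*(a) $0\le\psi(\rho z)\le2n\log\frac1{1-\rho}$ for $0<\rho<1$.*

*(b) $\psi_{v\bar v}(z)\ge\|v\|_z^2/4$.*

*(c) For $1\le m\le4$, a derivative of $\psi$ at $z$ in directions $v_1,\dots,v_m$, each holomorphic or antiholomorphic, has modulus at most $C_n\|v_1\|_z\cdots\|v_m\|_z$.*

**Proof.** (a) We have $K(z,z)\ge1/\mathrm{Vol}(\Omega)$, with equality at $0$ since $\Omega$ is balanced. This gives the lower bound. The upper bound follows from $\rho z+(1-\rho)\Omega\subset\Omega$ and the monotonicity of the Bergman kernel.

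(b) Let $f\colon\Omega\to\Delta$ be holomorphic with $f(z)=0$. Recall that
$$K(z,z)\,\psi_{v\bar v}(z)=\sup\{|h_v(z)|^2\colon\ h\text{ holomorphic},\ \|h\|_{L^2}\le1,\ h(z)=0\}.$$
The choice $h=fK(\cdot,z)/\sqrt{K(z,z)}$ gives $\psi_{v\bar v}(z)\ge|f_v(z)|^2$.

Now let $\|v\|_z=1$. After multiplying $v$ by a unimodular number we may assume $z+v\in b\Omega$. A supporting hyperplane at this point gives a complex affine function $\lambda$ with $\lambda(z)=0$, $\Re\lambda(z+v)=1$ and $\Re\lambda<1$ on $\Omega$. The function $f=\lambda/(2-\lambda)$ maps $\Omega$ to $\Delta$, and $|f_v(z)|\ge1/2$.

(c) Let $\|x\|_z<1/2$. Then $z+2x\in\Omega$. The map $\zeta\mapsto(\zeta+z+2x)/2$ sends $\Omega$ into itself and $z$ to $z+x$. Therefore $K(z+x,z+x)\le4^nK(z,z)$. Consider
$$k(x,y)=K(z+x,z+y)/K(z,z).$$
This function is holomorphic in $(x,\bar y)$, and $k(0,0)=1$. By the Cauchy–Schwarz inequality, $|k|\le4^n$ when $\|x\|_z,\|y\|_z<1/2$. The Cauchy estimates bound its derivatives at $(0,0)$ of order at most four, in unit directions, by a constant depending only on $n$. The derivatives of $\psi$ at $z$ are universal polynomials in these. ∎

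**LEMMA 3.2** *Let $1/2\le\rho<1$ and $z\in\Omega$. Then $\|\rho v\|_{\rho z}\le\|v\|_z$. If also $\rho\ge p(z)$, then $\|\rho v\|_{\rho z}\ge\|v\|_z/4$.*

**Proof.** The first inequality follows from $\rho\Omega\subset\Omega$. The second is clear for $z=0$. For $z\ne0$ write $p=p(z)$ and
$$z=\theta\rho z+(1-\theta)\frac zp,\qquad \theta=\frac{1-p}{1-\rho p}\ge\frac1{1+p}\ge\frac12 .$$
Since $z/p\in\overline\Omega$, the inclusion $\rho z+a\Delta v\subset\Omega$ implies $z+\theta a\Delta v\subset\Omega$. So $\|v\|_z\le2\|v\|_{\rho z}\le4\|\rho v\|_{\rho z}$. ∎

## 4. Proof of Lemma 2.1, Part 2. Completion of the construction

Since $s$ is nonincreasing and square integrable, it tends to $0$. Let $\mu$ be the positive measure on $[0,\infty)$ with $\mu([t,\infty))=s(t)^2$. Its mass is at most $1$, and $\int L\,d\mu(L)=\int_0^\infty s^2$. Define
$$\rho_L=1-\tfrac12e^{-L},\qquad \varphi(z)=\int_0^\infty\psi(\rho_Lz)\,d\mu(L).$$
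On a compact subset of $\Omega$, each derivative of the integrand is bounded independently of $L$. So $\varphi$ is smooth and may be differentiated under the integral.

By Lemma 3.1(a), $0\le\psi(\rho_Lz)\le2n(L+\log2)$. This gives (i).

Fix $z$ and write $|v|_L=\|\rho_Lv\|_{\rho_Lz}$. By Lemma 3.1(b),
$$\varphi_{v\bar v}(z)\ge\frac14\int|v|_L^2\,d\mu(L). \tag{4.1}$$
If $L\ge t(z)$ then $\rho_L\ge p(z)$, so $|v|_L\ge\|v\|_z/4$ by Lemma 3.2. These values of $L$ have measure $s(t(z))^2$. This gives (ii).

Each function $\psi(\rho_L\,\cdot)$ is a potential for a pullback of the Bergman metric, so its form $Q$ is nonnegative. Integration gives $Q_\varphi\ge0$, which is (iii).

Finally, by Lemma 3.1(c) and Lemma 3.2, the derivative in (iv) has modulus at most
$$C_n\int|v|_L^j|w|_L^k\,d\mu\le C_n\|w\|_z^k\int|v|_L^j\,d\mu\le C_n\|w\|_z^k\Bigl(\int|v|_L^2\,d\mu\Bigr)^{j/2}.$$
The last step uses $j\le2$ and the fact that $\mu$ has mass at most $1$. Now (4.1) gives (iv). This proves Lemma 2.1, and with it Theorem 1.1. ∎

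## 5. Completion of the proof of Theorem 1.2

Clearly (i) implies (ii), so we must show that (ii) implies (iii). The first step is Yang's argument [Y1]. The second replaces his use of the Schwarz lemma by an estimate along a single radius.

Let the metric be as in (ii). Changing the base point only shifts the argument of $\kappa$, so we may measure $r$ from $0$. Let $v,w$ be constant vectors with $v\ne0$. Restrict $u$ in (2.1) to multiples of $v$. This gives
$$(\log|v|^2)_{w\bar w}\ge-\frac{R(v,w)}{|v|^2}\ge|w|^2. \tag{5.1}$$

Take $e_1,e_2$ as in Section 2. For $\zeta\in\Delta$, let $G(\zeta)$ and $H(\zeta)$ be the squared lengths of $e_1$ and $e_2$ at the point $\zeta e_1$.

Apply (5.1) with $v=w=e_2$ on the disc $\zeta e_1+\Delta e_2\subset\Omega$. The Ahlfors–Schwarz lemma gives $H(\zeta)\le2$. With $v=e_2$ and $w=e_1$, (5.1) gives $(\log H)_{\zeta\bar\zeta}\ge G$. Since $\log H$ is bounded above, Jensen's formula yields
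$$\int_\Delta G(\zeta)\log\frac1{|\zeta|}\,dA(\zeta)<\infty.$$
By Fubini's theorem, after multiplying $e_1$ by a suitable unimodular number,
$$\int_0^1G(x)(1-x)\,dx<\infty. \tag{5.2}$$

Let $\sigma(x)=\int_0^x\sqrt G$ be the length of the segment from $0$ to $xe_1$. By completeness, $\sigma(x)\to\infty$ as $x\to1$.

By the Hahn–Banach theorem there is a linear functional $\lambda$ with $|\lambda|\le p$ and $\lambda(e_1)=1$. The function $h=\Re\frac{1+\lambda}{1-\lambda}$ is positive and pluriharmonic on $\Omega$, hence harmonic for our metric.

We use the Cheng–Yau estimate [CY]: if $h>0$ is harmonic on a geodesic unit ball of a complete manifold and $\mathrm{Ric}\ge-k^2$ on that ball, then $|\nabla\log h|\le C(1+k)$ at the center. Here $C$ depends only on the dimension. On the unit ball about $xe_1$ we have $r\le\sigma(x)+1$. Therefore
$$\frac1{1-x}\le\frac d{dx}\log h(xe_1)\le C\kappa(\sigma(x)+1)\sqrt{G(x)}.$$
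It follows that
$$G(x)(1-x)\ge\frac{\sigma'(x)}{C\kappa(\sigma(x)+1)}.$$
Integrating and using (5.2), we get $\int_0^\infty d\sigma/\kappa(\sigma+1)<\infty$. This is (1.1). ∎

## 6. Homogeneous domains and Teichmüller spaces

**Proof of Corollary 1.1.** Pull back the metric of Theorem 1.1 by the immersion $f\colon X\to\Omega$. The result has $\mathrm{Bisec}\le-1$. Suppose that a divergent path $\gamma$ in $X$ has finite length. Then $f\circ\gamma$ has finite length for a complete metric on $\Omega$, so it stays in a compact set. On that set the metric is comparable with the Bergman metric. So $\gamma$ has finite length for the pullback of the Bergman metric, a contradiction. ∎

**Proof of Corollary 1.2.** It suffices to check the hypothesis of Corollary 1.1 for each factor. In both cases the target is a Siegel upper half space, which is biholomorphic to a bounded symmetric domain.

A bounded homogeneous domain has a holomorphic embedding into a Siegel upper half space that is equivariant for a transitive group of automorphisms, acting on the target through the symplectic group [I]. The pullback of the Bergman metric is then homogeneous, hence complete.

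Now let $S$ be a closed surface of genus $g\ge2$. Let $S'\to S$ be the covering with group $H_1(S;\mathbb Z/2)$. Define $f$ on $T_g$ by lifting complex structures to $S'$ and taking the period matrix.

*The map $f$ is an immersion.* The surface $S'$ is never hyperelliptic. Otherwise the covering group, which acts freely, would embed in $PGL_2(\mathbb C)$ after division by the hyperelliptic involution. This is impossible for $(\mathbb Z/2)^{2g}$ with $g\ge2$. By Max Noether's theorem, the period map is an immersion at nonhyperelliptic points. The lifting map between the Teichmüller spaces is a holomorphic immersion, so $f$ is one too.

*Essential simple closed curves in $S$ lift to nonseparating curves.* For a nonseparating curve this follows by projecting homology classes. For a separating curve, both sides have positive genus. The dual graph of its preimage is then a complete bipartite graph with at least four vertices on each side, and no edge disconnects it.

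*The pullback of the Bergman metric is complete.* Along a path of finite length, the period matrices stay in a compact set. So the Hodge norms of the nonzero integral classes of $S'$ are bounded below.

By the collar lemma, a very short geodesic of $S$ lifts to the core of an annulus of very large modulus $M$ in $S'$. The class of this core is nonzero, and its squared Hodge norm is at most $1/M$. Hence the systole of $S$ is bounded below along the path.

Every mapping class lifts to $S'$, so the pullback metric is invariant under the mapping class group. By Mumford's compactness theorem, it is comparable with the Teichmüller metric wherever the systole is bounded below. The path therefore has finite Teichmüller length and is not divergent. (See [FM] for the facts from Teichmüller theory used here.) ∎

## 7. Proof of Theorem 1.3

*Necessity.* This is the Omori–Yau argument. Let $F\colon X\to\mathbb C^N$ be a complete bounded holomorphic immersion with $\mathrm{Ric}\ge-C\kappa(r)^2$. Suppose that $W(r)=\int_0^rdx/\kappa(x)$ tends to infinity.

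The Laplacian of $|F|^2$ is a positive constant $b$. So the supremum of $|F|^2$ exceeds its maximum on $\{r\le1\}$. For small $\varepsilon>0$, the function $|F|^2-\varepsilon W(r)$ therefore attains its maximum at a point where $r=r_0>1$. Since $W$ is concave, $|F|^2-\varepsilon r/\kappa(r_0)$ has a maximum at the same point.

By the comparison theorem, the Laplacian of $r$ there is at most $C'\kappa(r_0)$ in the barrier sense. Thus $b\le C'\varepsilon$, which is false for small $\varepsilon$.

*Sufficiency.* We use the Rudin–Shapiro recursion with small coefficients, as in [Fo], and interleave several lacunary series, as in [RU]. Take $s$ and $\ell$ from (2.3) with $c=1$, and put
$$\varepsilon_k=c_1\max_{0\le j\le k}2^{(j-k)/2}s(j\log2).$$
This sequence is square summable. Choose $c_1>0$ so that $\sum\varepsilon_k^2\le1$. Note that $\varepsilon_k/\sqrt2\le\varepsilon_{k+1}\le\varepsilon_k$.

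For a pair of polynomials $V=(P,Q)$ with a specified degree bound $d$, put
$$V^*(z)=z^d\bigl(\overline{Q(1/\bar z)},\,-\overline{P(1/\bar z)}\bigr).$$
On $b\Delta$ the vectors $V^*$ and $V$ are orthogonal and have the same length.

Fix an integer $m\ge4$. For $0\le k<m$ put $V_k=(1,0)$ and $d_k=0$. For $k\ge m$ put
$$T_k=\varepsilon_kz^{2^k}V_{k-m}^*,\qquad V_k=V_{k-m}+T_k,\qquad d_k=d_{k-m}+2^k\le2^{k+1}.$$
By orthogonality, $|V_k|^2$ is constant on $b\Delta$, with value in $[1,e]$. So $|V_k|,|V_k^*|\le2$ on $\Delta$, and Bernstein's inequality gives $|(V_k^*)'|\le2^{k+2}$. In particular,
$$|T_j'(z)|\le3\varepsilon_j2^j|z|^{2^j-1}\qquad(j\ge m).$$
The limits $F_i=\lim_{j\to\infty}V_{i+jm}$, $0\le i<m$, are bounded holomorphic maps. Put
$$F=(z,F_0,\dots,F_{m-1})\colon\Delta\to\mathbb C^{2m+1}.$$

Let $A_k=\{2^{-k-1}\le1-|z|\le2^{-k}\}$ and let $k\ge m$. On $A_k$ we have $|z|^{2^k}\ge1/4$ and $|V^*_{k-m}|\ge1-2^{2-m}$. Hence
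$$|T_k'|\ge\varepsilon_k2^k/8\quad\text{on }A_k.$$
On the same set,
$$|T_j'|\le3\varepsilon_k2^k\cdot2^{(j-k)/2}\quad(j<k),\qquad |T_j'|\le3\varepsilon_k2^k\cdot2^{j-k}e^{-2^{j-k-2}}\quad(j>k).$$
Take $m$ to be a large absolute constant. Then the terms with $j\ne k$ and $j\equiv k \pmod m$ sum to at most $\varepsilon_k2^k/16$.

So $|F'|$ is comparable with $\varepsilon_k2^k$ on $A_k$, uniformly in $k$. The finitely many $k<m$ are covered by the first coordinate of $F$. The Cauchy estimates then give $|F''|\le C\varepsilon_k4^k$ on $A_k$.

Write $t=\log\frac1{1-|z|}$. On $A_k$ we have $\varepsilon_k\ge c_1s(t)$. Consequently
$$|F'|\ge c_2\frac{s(t)}{1-|z|},$$
and the Gauss curvature is at least $-C|F''|^2/|F'|^4\ge-C'/s(t)^2$.

Multiplying $F$ by a large constant, we may assume $c_2\ge1$. Then $r\ge\ell(t)$, so the embedding $F$ is complete. Finally $1/s(t)=\kappa(\ell(t))\le\kappa(r)$, which gives the required curvature bound. ∎
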